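\documentclass[11pt]{amsart}
\usepackage{amssymb}

\def\Q{{\mathbf Q}}
\def\Z{{\mathbf Z}}
\def\F{{\mathbf F}}
\def\P{{\mathbf P}}
\def\LL{{\mathbf L}}
\def\Sch{{\mathbf S}}
\def\cA{{\mathcal A}}
\def\cE{{\mathcal E}}
\def\cF{{\mathcal F}}
\def\cG{{\mathcal G}}
\def\cK{{\mathcal K}}
\def\cL{{\mathcal L}}
\def\cM{{\mathcal M}}
\def\cO{{\mathcal O}}
\def\cV{{\mathcal V}}
\def\Gal{\mathrm{Gal}}
\def\End{\mathrm{End}}
\def\Ext{\mathrm{Ext}}
\def\Spec{\mathrm{Spec}}
\def\Sp{\mathrm{Sp}}
\def\cris{\mathrm{cris}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{ex}[thm]{Example}
\newtheorem{rem}[thm]{Remark}

\title{Intermediate jacobians in positive characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section{Definitions, notations, statements}

Throughout, $p$ is a prime, $k$ is an algebraic closure of $\F_p$, and
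$\ell$ runs over the primes different from $p$. Let $K$ be a finitely
generated field of characteristic $p$, with algebraic closure $\bar K$
and absolute Galois group $\Gal(K)$. For a smooth projective variety
$X$ over $K$ we put $H^i_\ell(X)=H^i(X_{\bar K},\Q_\ell)$. Every
representation of $\Gal(K)$ considered below comes from a lisse sheaf
on a model of $K$ of finite type over $\F_p$. It is called
{\sl effective} if the eigenvalues of the geometric Frobenius are
algebraic integers at all closed points of some such model. The
{\sl slopes} of a $g$-dimensional abelian variety are the slopes
$s_1\le\dots\le s_{2g}$ of its Newton polygon. They lie in $[0,1]$ and
satisfy $s_j+s_{2g+1-j}=1$.

Over the complex numbers, a Hodge substructure of $H^{2r+1}(X)(r)$ of
type $(1,0)+(0,1)$ is the $H^1$ of an abelian variety, namely of a piece
of the intermediate jacobian. In characteristic $p$ this analytic
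construction is not available. Nevertheless, Grothendieck's
generalization of the Tate conjecture \cite[\S 10.3]{Gr} predicts that
the abelian variety still exists:
\begin{itemize}
\item[(J)] every effective subrepresentation $V$ of
$H^{2r+1}_\ell(X)(r)$ is a subquotient of $H^1_\ell(B)$ for some
abelian variety $B$ over $K$.
\end{itemize}
When $V$ is the whole cohomology group, this is the characteristic $p$
form of a question of Mazur (see \cite{ACV}). The following two cases
are classical. The first is due to Honda and Tate \cite{Ta}, the second
to Drinfeld \cite{Dr}.

\begin{thm}
Assertion {\rm (J)} holds if $K$ is finite and $V$ is semisimple. It
also holds if $K$ is a global field and $V$ is an absolutely irreducible
two-dimensional representation with determinant $\Q_\ell(-1)$ on which
some inertia group has infinite image.
\end{thm}

Krishnamoorthy and P\'al \cite{KP} obtained results in rank two over
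bases of higher dimension. In higher rank, the constructions known to us
start from a lift to characteristic zero of Hodge level one, as in
\cite{De1}, or from a supply of algebraic cycles, as in \cite{ACV}. For
the third cohomology of an abelian variety of dimension at least $3$
there is no such lift, since $h^{3,0}\ne0$, and the cycles are in
general not known to exist. We answer the question for all the odd
cohomology groups of all abelian varieties.

\begin{thm}[Main Theorem]\label{main}
Let $A$ be a $g$-dimensional abelian variety over a finitely generated
field $K$ of characteristic $p$, with slopes $s_1\le\dots\le s_{2g}$,
and let $0\le r<g$. The following conditions are equivalent.
\begin{enumerate}
\item[(i)] $H^{2r+1}_\ell(A)(r)$ is effective for some $\ell$.
\item[(ii)] $s_1+\dots+s_{2r+1}\ge r$.
\item[(iii)] There exist a finite separable extension $K'/K$ and an
abelian variety $B'$ over $K'$ such that the $\Gal(K')$-modules
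$H^{2r+1}_\ell(A)(r)$ and $H^1_\ell(B')$ are isomorphic for all $\ell$.
\item[(iv)] There exists an abelian variety $B$ over $K$ such that
$H^{2r+1}_\ell(A)(r)$ is a direct summand of $H^1_\ell(B)$ for all
$\ell$.
\end{enumerate}
\end{thm}

Theorem \ref{main} is proved in \S\ref{proofm}, where exterior powers
are replaced by arbitrary Schur functors of several abelian varieties.

\begin{ex}
Let $g\ge3$ and $r=1$. A slope strictly between $0$ and $1/2$ occurs at
least three times. So the conditions of Theorem \ref{main} hold exactly
when all slopes of $A$ lie in $[1/3,2/3]$, or when the slopes are
$0,1/2,\dots,1/2,1$.
\end{ex}

When the monodromy is large we obtain (J) for all subrepresentations.

\begin{cor}\label{big}
Let $A_1,\dots,A_t$ be polarized abelian varieties over $K$. Suppose
that the Zariski closure of the image of $\Gal(K)$ on
$\bigoplus_i H^1_\ell(A_i)$ contains $\prod_i\Sp(H^1_\ell(A_i))$. Let
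$X$ be any product of copies of the $A_i$. Then every effective
subrepresentation of $H^{2r+1}_\ell(X)(r)$ is a direct summand of
$H^1_\ell(B)$ for some abelian variety $B$ over $K$.
\end{cor}

The method also applies to the product of a K3 surface and a
supersingular elliptic curve. It gives a substitute of dimension $21$
for the Kuga--Satake variety, which has dimension $2^{19}$.

\begin{thm}\label{kthree}
Let $p$ be odd. Let $X$ be a K3 surface over $K$ of height at least $3$,
with a polarization of degree prime to $p$, and let $E$ be a
supersingular elliptic curve over $\F_p$. Then over a finite separable
extension of $K$ there is an abelian variety $B$ of dimension $21$ such
that, for all $\ell$,
$$H^1_\ell(B)\cong H^2_\ell(X)_{\mathrm{prim}}(1)\otimes H^1_\ell(E).$$
\end{thm}

Corollary \ref{big} and Theorem \ref{kthree} are proved in
\S\ref{proofc}. We construct the abelian varieties predicted by (J), but
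not algebraic correspondences inducing the isomorphisms, so the
generalized Tate conjecture itself is not proved here. Nor do we prove
(J) for arbitrary $X$ and $V$.

\section{Proof of Main Theorem}\label{proofm}

The abelian variety is easy to write down when $A$ is supersingular. We
build it over a curve of supersingular points in the moduli space,
deform it by Serre--Tate theory, and show that the deformation is
algebraic. Serre--Tate theory was combined with a Lefschetz theorem in
\cite{KP}, to extend a given abelian scheme from an ample curve. Here
the required positivity comes from the Ekedahl--Oort stratification.

By an {\sl $F$-isocrystal} on a $k$-scheme of finite type we mean a
finite locally free crystal $\cM$ over $W(k)$, taken up to isogeny,
together with an isomorphism $\Phi:F^*\cM\to\cM$ in the isogeny
category. A {\sl $p$-quasi-isogeny} of abelian schemes is an isomorphism
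in the category where the groups of homomorphisms are tensored with
$\Z[1/p]$. A polarization of an abelian variety induces a perfect
alternating pairing on each of its first cohomology groups, with values
in the Tate object of weight $2$. Closed subsets carry their reduced
structure.

Both Theorem \ref{main} and Theorem \ref{kthree} rest on the following
criterion.

\begin{thm}\label{crit}
Let $S$ be a scheme of finite type over $\F_p$ with a lisse
$\Q_\ell$-sheaf $\cV_\ell$ for each $\ell$. Let $Z$ be a normal
irreducible projective variety over $k$ of dimension $n\ge2$, let
$Z^0\subset Z$ be open, and let $f:Z^0\to S$ be a morphism. Let $\cE$ be
an $F$-isocrystal on $Z^0$ with a perfect pairing
$\psi:\cE\otimes\cE\to\cO(-1)$. Assume the following.
\begin{enumerate}
\item[(i)] There are closed subsets
$\Sigma=Z_1\subset Z_2\subset\dots\subset Z_n=Z$ such that
$\Sigma\subset Z^0$ and $Z_j\setminus Z_{j-1}$ is affine for
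$2\le j\le n$.
\item[(ii)] The slopes of $\cE$ at the generic point lie in $[0,1]$.
\item[(iii)] There are a polarized supersingular abelian variety
$(B_0,\lambda_0)$ over $k$, an \'etale covering $\{\Sigma_\alpha\}$ of
$\Sigma$, and over each $\Sigma_\alpha$ isomorphisms of $(\cE,\psi)$ and
of the $f^*\cV_\ell$ with the constant objects $H^1_{\cris}(B_0)$ (with
its pairing) and $H^1_\ell(B_0)$. On each connected component of
$\Sigma_\alpha\times_\Sigma\Sigma_\beta$ all the transition maps are
induced by one $p$-quasi-isogeny of $B_0$ that preserves $\lambda_0$.
\item[(iv)] For some $x\in\Sigma(k)$ and some even power $q$ of $p$, the
point $f(x)$ is $\F_q$-rational and its geometric Frobenius acts on
every $\cV_\ell$ as the scalar $\sqrt q$.
\end{enumerate}
Then for every $y\in S(K)$ that lifts to a $\bar K$-point of $Z^0$ there
is an abelian variety $B'$ over a finite extension $K'$ of $K$ such that
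$H^1_\ell(B')\cong y^*\cV_\ell$ as $\Gal(K')$-modules for all $\ell$.
\end{thm}

The proof is given in \S\ref{proofA}.

\begin{rem}\label{descent}
Replacing $B'$ by a Frobenius twist, which is isogenous to it, one may
take $K'/K$ separable. The $H^1_\ell$ of the Weil restriction of $B'$ to
$K$ is then $y^*\cV_\ell\otimes\Q_\ell[\Gal(K)/\Gal(K')]$. It contains
$y^*\cV_\ell$ as a direct summand.
\end{rem}

Let $A$ be a $g$-dimensional abelian variety with slopes $s_j$, and let
$\mu=(\mu_1\ge\dots\ge\mu_{2g}\ge0)$ be a partition. We write $\Sch_\mu$
for the corresponding Schur functor and put
$$w(A,\mu)=\sum_{j=1}^{2g}\mu_j\Bigl(\frac12-s_j\Bigr)
=\sum_{j=1}^{g}(\mu_j-\mu_{2g+1-j})\Bigl(\frac12-s_j\Bigr)\ge0 .$$
The smallest and the largest slope of $\Sch_\mu H^1_{\cris}(A)$ are
$|\mu|/2\mp w(A,\mu)$. Main Theorem is a special case of the following
statement.

\begin{thm}\label{schur}
Let $A_1,\dots,A_t$ be abelian varieties over $K$ of positive dimensions
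$g_i$, and let $\mu^{(i)}$ be a partition of $m_i$ with at most $2g_i$
parts. Suppose that $\sum m_i=2r+1$ and
$\sum w(A_i,\mu^{(i)})\le1/2$. Then over a finite extension of $K$ there
is an abelian variety $B'$ such that, for all $\ell$,
$$H^1_\ell(B')\cong
V_\ell:=\Bigl(\bigotimes_i\Sch_{\mu^{(i)}}H^1_\ell(A_i)\Bigr)(r).$$
\end{thm}

Fix $N\ge3$ prime to $p$. Let $\cA_g$ be the moduli scheme over $\F_p$
of principally polarized abelian varieties of dimension $g$ with level
$N$ structure, and let $\cA_g^*$ be the minimal compactification of
$\cA_g\otimes k$. We use three facts about the Ekedahl--Oort strata.
\begin{enumerate}
\item[(a)] There are finitely many strata in $\cA_g\otimes k$, and each
is equidimensional. The closure of a stratum is its union with some
strata of smaller dimension. For $g\ge2$ the strata of dimension at most
$1$ consist of supersingular points \cite{Oo1}.
\item[(b)] The stratification extends to $\cA_g^*$, with the same
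dimensions and closure relations. Only strata of positive $p$-rank
acquire boundary points. All extended strata are affine (Boxer
\cite{Bo}, Goldring and Koskivirta \cite{GK}).
\item[(c)] For each symmetric Newton polygon $\xi$ there is a stratum,
the {\sl central stream}, on which the Newton polygon is constant and
equal to $\xi$. Over an algebraically closed field, every abelian
variety with polygon $\xi$ is isogenous to a member of it
\cite{Oo2,Oo3}.
\end{enumerate}

We also need a weak form of Rapoport--Zink uniformization \cite{RZ},
whose proof is recalled at the end of this Section.

\begin{lem}\label{local}
Let $\Sigma$ be a reduced $k$-scheme of finite type and of dimension at
most $1$, let $A$ be an abelian scheme over $\Sigma$ with supersingular
fibers, and let $x\in\Sigma(k)$. Then over some connected \'etale
neighborhood of $x$ the identity of $A_x$ extends to a
$p$-quasi-isogeny from the constant abelian scheme with fiber $A_x$ to
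$A$. It respects every polarization of $A$.
\end{lem}

\begin{proof}[Proof of Theorem \ref{schur}]
We begin by removing the trivial cases. If $w(A_i,\mu^{(i)})=0$, then
either $A_i$ is supersingular or $\Sch_{\mu^{(i)}}$ is a power of the
determinant. In the latter case $A_i$ may be replaced by a supersingular
variety of the same dimension. Over a finite extension of $K$, a
supersingular variety is isogenous to a power of a constant elliptic
curve $E$ with scalar Frobenius. So if all $A_i$ are supersingular, we
may take for $B'$ a power of $E$; note that $V_\ell$ is symplectic and
hence of even dimension. If an ordinary elliptic curve $A_i$ remains,
then $w(A_i,\mu^{(i)})=1/2$, the other $A_j$ are supersingular, and we
may take a power of $A_i$. Thus we assume that all elliptic curves among
the $A_i$ are supersingular and that some $A_i$ is not supersingular.

First, we choose $Z$. Put $S=\prod\cA_{g_i}$. By (c), after a finite
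extension of $K$ and isogenies, the $A_i$ define a point $y\in S(K)$
lying in a product of central streams. Take an irreducible component of
this product through $y$, and let $Z$ be the normalization of its
closure in $\prod\cA^*_{g_i}$. Let $Z^0$ be the preimage of $S\otimes k$.
By (a), $n=\dim Z\ge2$. Let $Z_j$ be the preimage of the union of all
products of strata of total dimension at most $j$. By (a) and (b) it is
closed, and $Z_j\setminus Z_{j-1}$ is a finite disjoint union of schemes
finite over affine schemes. The set $\Sigma=Z_1$ lies in $Z^0$, has
dimension at most $1$, and all the universal abelian schemes are
supersingular over it. In particular, condition (i) of Theorem
\ref{crit} holds. By Lemma \ref{lef} below, $\Sigma$ is nonempty and
connected.

Second, we define $\cV_\ell$ and $\cE$ by the formula for $V_\ell$,
applied to the relative $\ell$-adic and crystalline $H^1$ of the
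universal abelian schemes. For $\cE$ we use the Schur functors over
$\Z$, which preserve local freeness. The generic slopes of $\cE$ differ
from $1/2$ by at most $\sum w(A_i,\mu^{(i)})$, which gives (ii).
Condition (iv) holds at every supersingular point. Up to isogeny, the
functor $\bigotimes\Sch_{\mu^{(i)}}H_i$ is cut out of
$\bigotimes H_i^{\otimes m_i}$ by an idempotent $e$ of the group algebra
$\Q[\prod\mathfrak S_{m_i}]$. Using orthogonal projection, we choose $e$
fixed by the involution $\sigma\mapsto\sigma^{-1}$. Then the product of
the polarization pairings restricts to a perfect pairing $\psi$ on
$\cE$.

Third, we construct $B_0$. Fix $x_0\in\Sigma(k)$ and let $C_1,\dots,C_t$
be the polarized supersingular varieties attached to it. Put
$$R=\bigotimes_i\bigl(\End(C_i)\otimes\Q\bigr)^{\otimes m_i}.$$
Each factor is a matrix algebra over the quaternion algebra $D$ ramified
at $p$ and $\infty$, and the number of factors is odd. Hence $R$ is also
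a matrix algebra over $D$. The product $*$ of the Rosati involutions is
a positive involution of $R$. In each cohomology theory, $R$ acts on the
right on $\bigotimes H^1(C_i)^{\otimes m_i}$ and spans its whole algebra
of linear endomorphisms, and $*$ is the adjoint involution of the
product pairing.

The permutations of the tensor factors are given by elements of $R$ that
do not depend on the cohomology theory. Indeed, the tensor square of a
central simple algebra contains a canonical element, the Goldman
element, which becomes the transposition under every splitting
\cite[\S 3]{KMRT}. So $e$ defines an idempotent of $R$ with $e^*=e$, and
$eRe\cong\mathrm M_h(D)$, where $2h$ is the rank of $\cE$. Choose a
supersingular abelian variety $B_0$ of dimension $h$ and an
identification $\End(B_0)\otimes\Q=eRe$. Every positive involution of
$\mathrm M_h(D)$ is the adjoint involution of a positive definite
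hermitian form, so $*$ is the Rosati involution of some polarization
$\lambda_0$ of $B_0$.

There are $eRe$-linear isomorphisms
\begin{equation}\label{fibre}
\cV_{\ell,x_0}\cong H^1_\ell(B_0),\qquad
\cE_{x_0}\cong H^1_{\cris}(B_0).
\end{equation}
In the first case both sides are simple modules over
$eRe\otimes\Q_\ell$. In the second case both sides are isocrystals of
rank $2h$ and pure slope $1/2$, all of whose endomorphisms come from
$eRe\otimes\Q_p$, and one applies the Skolem--Noether theorem. The
pairing $\psi$ and the pairing of $\lambda_0$ have the same adjoint
involution, so they differ by a factor in $\Q_p^*$. We rescale $\psi$ on
all of $Z^0$ so that they agree.

Let $\Gamma$ be the group of tuples $\gamma=(\gamma_i)$, where
$\gamma_i\in\End(C_i)[1/p]$ and $\gamma_i^*\gamma_i=1$. The element
$\bigotimes\gamma_i^{\otimes m_i}$ commutes with $e$. Hence
$$\theta(\gamma)=e\cdot\bigotimes_i\gamma_i^{\otimes m_i}$$
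defines a homomorphism from $\Gamma$ to the unitary group of $(eRe,*)$,
and \eqref{fibre} carries the action of $\gamma$ to that of
$\theta(\gamma)$. The $\Z[1/p]$-span of $\theta(\Gamma)$ is a ring that
is finitely generated as a $\Z[1/p]$-module. After replacing $B_0$ by an
isogenous variety, with the induced polarization, we may therefore
assume that $\theta(\Gamma)\subset\End(B_0)[1/p]$.

Fourth, apply Lemma \ref{local} to each universal abelian scheme. Since
$\Sigma$ is connected, we obtain an \'etale covering
$\{\Sigma_\alpha\}$ and, over each $\Sigma_\alpha$, polarization
preserving $p$-quasi-isogenies from the constant schemes $C_i$ to the
universal ones. The transition maps are locally constant with values in
$\Gamma$. Together with \eqref{fibre} and $\theta$, this gives (iii).
Now Theorem \ref{crit} applies to $y$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
On a dense open subset of a model of $K$, the reductions of $A$ have the
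same slopes as $A$. At such a point, with residue field $\F_q$, the
smallest valuation of a Frobenius eigenvalue on $H^{2r+1}_\ell(A)(r)$ is
$s_1+\dots+s_{2r+1}-r$, if $q$ has valuation $1$. So (i) implies (ii).
Condition (ii) says that $w(A,\mu)\le1/2$ for $\mu=(1^{2r+1})$. Thus
(iii) and (iv) follow in turn from Theorem \ref{schur} and Remark
\ref{descent}. Finally, $H^1_\ell(B)$ is effective, so (iv) implies (i).
\end{proof}

\begin{proof}[Proof of Lemma \ref{local}]
Let $O$ be the henselization of the local ring at $x$; we may assume
that it has dimension $1$. Its normalization $\tilde O$ is a product of
strictly henselian discrete valuation rings $O_j$. The geometric generic
fiber of $A$ over $O_j$ is isogenous to $A_x$, since both are
supersingular. The Tate modules are unramified, so such an isogeny is
defined over the fraction field of $O_j$, and it extends over $O_j$.
Composing with a constant quasi-isogeny, we get a quasi-isogeny over
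$O_j$ that is the identity at the closed point.

Let $\mathfrak c$ be the conductor of $\tilde O$ in $O$. By Drinfeld's
rigidity lemma \cite[\S 1.1]{Ka2}, the identity of $A_x$ lifts uniquely
to a quasi-isogeny over the artinian rings $O/\mathfrak c$ and
$\tilde O/\mathfrak c$. So the quasi-isogenies over $\tilde O$ and
$O/\mathfrak c$ agree over $\tilde O/\mathfrak c$. After clearing
denominators they glue over
$O=\tilde O\times_{\tilde O/\mathfrak c}O/\mathfrak c$. The result
spreads out to a connected \'etale neighborhood. It is an isomorphism on
all $\ell$-adic Tate modules and respects polarizations, because this is
so at $x$.
\end{proof}

\section{Algebraization of abelian schemes}\label{proofA}

The proof of Theorem \ref{crit} uses two lemmas. The first combines a
bound of Roth and Vakil \cite{RV} for cohomological dimension with
Hartshorne's formal duality \cite[Ch.~III]{Ha}.

\begin{lem}\label{lef}
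Let $Z$, $Z^0$ and $\Sigma$ be as in Theorem \ref{crit}{\rm (i)}. Let
$\pi:T\to Z^0$ be a proper surjective morphism from a normal irreducible
variety, put $\Sigma'=\pi^{-1}(\Sigma)$, and let $U\subset T$ be an open
neighborhood of $\Sigma'$. Then:
\begin{enumerate}
\item[(i)] If $\cF$ is a vector bundle on $U$, every section of its
formal completion along $\Sigma'$ comes from a section of $\cF$ on some
open neighborhood of $\Sigma'$.
\item[(ii)] $\Sigma'$ is nonempty and connected.
\item[(iii)] Every section over $\Sigma'$ of a finite \'etale $U$-scheme
extends uniquely to $U$.
\end{enumerate}
\end{lem}

The second is a higher-dimensional variant of a theorem of Katz on
curves \cite[\S 2.6]{Ka1}. The chain of elementary modifications in its
proof is the one used in \cite{BS} to resolve Schubert varieties.

\begin{lem}\label{bt}
Let $Y$ be an irreducible variety over $k$ and $\cE$ an $F$-isocrystal
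on $Y$ whose generic slopes lie in $[0,1]$. Then there are a smooth
irreducible variety $T$, a proper surjective morphism $T\to Y$, and a
$p$-divisible group $\cG$ on $T$ whose Dieudonn\'e crystal is isogenous
to the pullback of $\cE$.
\end{lem}

Both lemmas are proved at the end of this Section. We shall use the two
Main Theorems of de Jong \cite{dJ1}. The Dieudonn\'e functor is an
anti-equivalence between $p$-divisible groups and Dieudonn\'e crystals
on a smooth $k$-scheme. It is fully faithful up to isogeny on every
reduced $k$-scheme of finite type.

\begin{rem}\label{ample}
Let $M$ be the moduli scheme over $k$ of abelian varieties $B$ of given
dimension, with a polarization of given degree (possibly divisible by
$p$) and a level $\ell$ structure, $\ell\ge3$. Then
$\cL=\det\omega_B\otimes\det\omega_{B^\vee}$ is ample on $M$. Indeed,
Zarhin's trick $B\mapsto(B\times B^\vee)^4$ \cite[Ch.~IX]{MB} maps $M$
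to a moduli scheme of principally polarized varieties. There the Hodge
bundle is ample \cite[Ch.~V]{FC}, and it pulls back to $\cL^{4}$. The
map is quasi-finite, because an abelian variety has, up to isomorphism,
finitely many direct factors and finitely many polarizations of given
degree.
\end{rem}

\begin{proof}[Proof of Theorem \ref{crit}]
Apply Lemma \ref{bt} to $Z^0$ and $\cE$. We get $\pi:T\to Z^0$ and
$\cG$. Put $\Sigma'=\pi^{-1}(\Sigma)$, and write $\cV_\ell$ also for the
pullback to $T$. The pairing $\psi$ gives a quasi-isogeny
$\lambda_\cG:\cG\to\cG^\vee$. Choose $a\ge0$ such that
$p^a\lambda_\cG$ is a homomorphism.

First, we construct an abelian scheme on $\Sigma'$. We may assume that
the covering $\{\Sigma_\alpha\}$ consists of finitely many affine
schemes. The schemes $\Sigma'_\alpha=\Sigma_\alpha\times_\Sigma\Sigma'$
are reduced. By (iii) and full faithfulness there is a quasi-isogeny
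$B_0[p^\infty]\to\cG$ over $\Sigma'_\alpha$. Dividing
$B_0\times\Sigma'_\alpha$ by the kernel of a suitable $p$-power multiple
of it, we get an abelian scheme $B_\alpha$ with
$B_\alpha[p^\infty]=\cG$, together with a $p$-quasi-isogeny
$B_0\times\Sigma'_\alpha\to B_\alpha$ that induces the given
quasi-isogeny.

The transition maps of (iii) give $p$-quasi-isogenies
$B_\alpha\to B_\beta$ over the overlaps. They induce the identity of
$\cG$. Hence they are isomorphisms and satisfy the cocycle condition.
The transport of $p^a\lambda_0$ to $B_\alpha$ induces $p^a\lambda_\cG$
on $\cG$. So it is a homomorphism, and therefore a polarization. These
polarizations agree on the overlaps. By \'etale descent we obtain a
polarized abelian scheme $B_{\Sigma'}$ over $\Sigma'$ whose polarized
$p$-divisible group is the restriction of $(\cG,p^a\lambda_\cG)$. Again
by (iii), its relative $H^1_\ell$ is isomorphic to
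$\cV_\ell|_{\Sigma'}$ for every $\ell$.

Fix an odd prime $\ell_0\ne p$ and a lattice $\Lambda$ in
$\cV_{\ell_0}$ on $T$. For some $b$, the integral $\ell_0$-adic $H^1$ of
$B_{\Sigma'}$ lies between $\ell_0^b\Lambda$ and $\ell_0^{-b}\Lambda$.
Replace $T$ by a connected finite \'etale cover on which
$\ell_0^{-b}\Lambda/\ell_0^{b+1}\Lambda$ is constant, and pull
everything back. Then $B_{\Sigma'}[\ell_0]$ is constant, and we choose a
level $\ell_0$ structure.

Second, we deform. By the Serre--Tate theorem \cite[\S 1.2]{Ka2}, the
pair $(\cG,p^a\lambda_\cG)$ determines compatible lifts of
$B_{\Sigma'}$, with its polarization and level structure, to all
infinitesimal neighborhoods of $\Sigma'$ in $T$. They define a morphism
$\hat\varphi:\hat T\to M$ from the formal completion of $T$ along
$\Sigma'$ to a moduli scheme as in Remark \ref{ample}. The invariant
differentials of an abelian scheme are those of its $p$-divisible group.
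Hence $\hat\varphi^*\cL$ is the completion of the line bundle
$\det\omega_\cG\otimes\det\omega_{\cG^\vee}$, which is defined on all of
$T$.

Third, we algebraize. Choose sections of a power of $\cL$ that give an
immersion $M\hookrightarrow\P^d$. By Lemma \ref{lef}(i), their pullbacks
under $\hat\varphi$ come from sections on a neighborhood $U$ of
$\Sigma'$. After shrinking $U$, these define a morphism
$\varphi:U\to\P^d$. The equations of the closure of $M$ hold on
$\hat T$, and hence on the irreducible variety $U$. Since
$\varphi(\Sigma')\subset M$, we may shrink $U$ so that
$\varphi(U)\subset M$. We obtain an abelian scheme $B$ over $U$ that
extends $B_{\Sigma'}$.

Fourth, we identify its cohomology. Let $\Lambda_1$ be the relative
$H^1$ of $B$ with coefficients in $\Z_\ell$, and let $\Lambda_2$ be a
lattice in $\cV_\ell|_U$. After scaling, the isomorphism found over
$\Sigma'$ maps $\Lambda_1$ into $\Lambda_2$. Modulo $\ell^j$ it is a
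section over $\Sigma'$ of the finite \'etale $U$-scheme
$\mathrm{Hom}(\Lambda_1/\ell^j,\Lambda_2/\ell^j)$. By Lemma
\ref{lef}(iii), these sections extend compatibly to a map
$\Lambda_1\to\Lambda_2$ on $U$. After tensoring with $\Q_\ell$ it is an
isomorphism at one point, hence everywhere.

Fifth, we pass to a finite field. Let $x'\in\Sigma'(k)$ lie over the
point $x$ of (iv). Enlarging $q$, we may assume that $T$, $U$, $B$, $x'$
and the map $T\to S$ are defined over $\F_q$. Call the models of the
first two $T_0$ and $U_0$. Since $B_{x'}$ is supersingular, we may also
assume that its Frobenius is the integer $\sqrt q$. The group
$\pi_1(U_0,x')$ is topologically generated by $\pi_1(U,x')$ and the
Frobenius at $x'$. The latter acts as $\sqrt q$ on both
$\Lambda_1\otimes\Q_\ell$ and $\cV_\ell$. So the isomorphism between
these sheaves is defined over $U_0$.

Finally, $y$ lifts to a point $y'\in T_0(K')$ for some finite extension
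$K'/K$. As $T_0$ is smooth and geometrically irreducible, $y'$ extends
to a $K'[[u]]$-point whose generic point lies in $U_0$. The pullback of
$B$ to $K'((u))$ has unramified $H^1_\ell$, because $\cV_\ell$ is lisse
on $T_0$. By the N\'eron--Ogg--Shafarevich criterion it has good
reduction. Its special fiber is the required $B'$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lef}]
We first recall the bound of \cite{RV}. Suppose that a separated
$k$-scheme $Y$ of finite type has closed subsets
$\emptyset=Y_0\subset\dots\subset Y_c=Y$ with affine differences. Then
$H^i(Y,\cF)=0$ for all $i\ge c$ and all quasi-coherent $\cF$. This is
clear for $c=1$. For $c\ge2$, induction applies to $Y\setminus Y_1$ and
to its intersection with any affine open subset of $Y$. So the local
cohomology sheaves $\mathcal H^i_{Y_1}(\cF)$ vanish for $i\ge c$. The
others are quasi-coherent and supported on the affine set $Y_1$, hence
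acyclic. Therefore $H^i_{Y_1}(Y,\cF)=0$ for $i\ge c$, and the long exact
sequence gives the bound. In particular, coherent cohomology of
$Y=Z\setminus\Sigma$ vanishes in degrees $\ge n-1$.

Let $I$ be the ideal of $\Sigma$, let $\mathcal N$ be a line bundle on
$Z$, and let $\omega^\bullet$ be the dualizing complex of $Z$. Serre
duality and Deligne's formula give
$$\varinjlim_m H^i(Z,I^m\mathcal N)^\vee
=\varinjlim_m\Ext^{-i}(I^m\mathcal N,\omega^\bullet)
=H^{-i}(Y,\mathcal N^{-1}\otimes\omega^\bullet).$$
Let $\cK^j$ be the cohomology sheaf of $\omega^\bullet$ in degree $-j$,
where $0\le j\le n$. For $i=0,1$ the last group is built from the groups
$H^{j-i}(Y,\mathcal N^{-1}\otimes\cK^j)$. For $j=n$ they vanish by the
bound above. For $j<n$ they vanish because $Z$ satisfies Serre's
condition $S_2$, so that the support of $\cK^j$ has dimension at most
$j-2$. Thus the inverse systems of finite-dimensional spaces
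$H^0(Z,I^m\mathcal N)$ and $H^1(Z,I^m\mathcal N)$ are pro-zero. It
follows that
\begin{equation}\label{formal}
H^0(Z,\mathcal N)=\varprojlim_m H^0(Z,\mathcal N/I^m\mathcal N).
\end{equation}
Taking $\mathcal N=\cO$, we see that $\Sigma$ is nonempty.

To prove (i), we shrink $Z^0$ so that $T\subset U$; this is possible
since $\pi$ is proper. By the theorem on formal functions, a formal
section of $\cF$ along $\Sigma'$ is the same as a formal section of
$\pi_*\cF$ along $\Sigma$. The coherent sheaf $\pi_*\cF$ is torsion
free, so it embeds in the restriction to $Z^0$ of some
$\cO_Z(c)^{\oplus d}$. By \eqref{formal}, our formal section comes from
a global section of $\cO_Z(c)^{\oplus d}$. Its image in the quotient by
$\pi_*\cF$ vanishes formally along $\Sigma$. By Krull's theorem it
vanishes on a neighborhood of $\Sigma$. This proves (i).

By (i), an idempotent formal function along $\Sigma'$ comes from an
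idempotent function on an irreducible variety. This proves (ii).

Let $\rho:U_1\to U$ be finite \'etale. A section over $\Sigma'$ lifts to
the formal completion, and so defines a formal section of the dual of
$\rho_*\cO$. By (i) it comes from a linear map $\rho_*\cO\to\cO$ near
$\Sigma'$. This map is a ring homomorphism, since it is one formally.
Hence $\rho$ has a section on a neighborhood of $\Sigma'$ extending the
given one. It extends to $U$ because $U$ is normal, and it is unique
because $U$ is connected.
\end{proof}

\begin{proof}[Proof of Lemma \ref{bt}]
Fix an algebraic closure $\Omega$ of the function field of $Y$. All
alterations below come with an embedding of their function field in
$\Omega$. By \cite{dJ2} we may assume that $Y$ is smooth. Let $\cM$ be a
locally free crystal representing $\cE$, and let $P$ be its value on
$W(\Omega)$. By the Dieudonn\'e--Manin classification, there is a
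lattice $Q\subset P$ with $pQ\subset\Phi Q\subset Q$. We argue by
induction on the least $a$ such that $p^aP\subset Q$.

Suppose that $a=0$. On an affine open subset, choose a smooth formal
lift with ring $\tilde R$ and a lift of Frobenius. The matrices of
$\Phi$ and $p\Phi^{-1}$ have entries in $\tilde R[1/p]$ that become
integral in $W(\Omega)[1/p]$. Since $\tilde R/p\to\Omega$ is injective,
these entries lie in $\tilde R$. So $\cM$ is a Dieudonn\'e crystal, and
it comes from a $p$-divisible group.

Suppose that $a>0$, and put $P_1=Q+pP$, so that $p^{a-1}P_1\subset Q$.
Let $H$ be the vector bundle with connection obtained by evaluating
$\cM$ on $Y$. The subspace $P_1/pP$ is an $\Omega$-point of a Grassmann
bundle of $H$. Replace $Y$ by a smooth alteration of the closure of this
point. Then $P_1/pP$ is the fiber of a subbundle $H'\subset H$. Next
replace $Y$ by its normalization in the field of $p$-th roots of its
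rational functions. This Frobenius cover is again smooth, and its
differential is zero. Therefore the pullback of $H'$ is horizontal.

On each local smooth formal lift, take the preimage of $H'$ in the value
of $\cM$. It is locally free and stable under the connection. These
modules glue, because the comparison isomorphisms between different
lifts reduce to the identity of $H$. They form a locally free crystal,
isogenous to $\cM$, whose value on $W(\Omega)$ is $P_1$. The induction
hypothesis applies to it.
\end{proof}

\section{Proof of Corollary \ref{big} and Theorem \ref{kthree}}
\label{proofc}

\begin{proof}[Proof of Corollary \ref{big}]
The cyclotomic character of $K$ has infinite image. So the Zariski
closure of the Galois image is the split reductive group of tuples of
symplectic similitudes with a common multiplier. It therefore suffices
to treat an irreducible effective $V$. Such a $V$ has the form
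$(\bigotimes_iW_i)(j)$, where $W_i$ is the highest weight constituent of
$\Sch_{\mu^{(i)}}H^1_\ell(A_i)$ and $\mu^{(i)}$ has at most $\dim A_i$
parts. Since $V$ has weight one, $\sum|\mu^{(i)}|=2j+1$.

Choose a closed point of a model of $K$ at which all $A_i$ have their
generic slopes. For each $i$, choose from every dual pair of Frobenius
eigenvalues one of valuation at most $1/2$, and order the chosen
eigenvalues $\alpha_{i,1},\alpha_{i,2},\dots$ by increasing valuation.
The product $\prod_c\alpha_{i,c}^{\mu^{(i)}_c}$ is an eigenvalue on
$W_i$, because it corresponds to an extreme weight. Hence $V$ has an
eigenvalue of valuation $1/2-\sum_i w(A_i,\mu^{(i)})$. This number is
nonnegative, as $V$ is effective. Now apply Theorem \ref{schur} and
Remark \ref{descent}.
\end{proof}

For Theorem \ref{kthree} we may assume that the polarization is
primitive. Let $S$ be the special fiber of the integral canonical model,
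at a neat level, of the spin Shimura variety attached to the primitive
K3 lattice of the given degree. It is finite over a moduli scheme of
polarized abelian varieties, and so carries the Kuga--Satake abelian
scheme $A$. It also carries sheaves $\LL_\ell$ and an $F$-isocrystal
$\LL_{\cris}$ of rank $21$. These are subobjects of the endomorphisms of
the relative $H^1$ of $A$, equipped with nondegenerate quadratic forms.
The following facts are known.
\begin{enumerate}
\item[(d)] After a finite extension of $K$, the surface $X$ defines a
point $y\in S(K)$ at which the $\LL_\ell$ and $\LL_{\cris}$ are the
realizations of $H^2(X)_{\mathrm{prim}}(1)$ \cite{MP1}. At closed points
of $S$, Frobenius has the same characteristic polynomial on all these
realizations \cite{Ki}.
\item[(e)] $S\otimes k$ has one Ekedahl--Oort stratum of each pure
dimension $0,\dots,19$, and the strata of dimension at most $j$ form a
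closed subset. For $1\le h\le10$, the stratum of dimension $20-h$ is the
locus where the extreme slopes of $\LL_{\cris}$ are $\pm1/h$. On the
other strata $A$ is supersingular \cite{ShZ}. In its closure, each
stratum is the nonvanishing locus of a section of a power of the ample
Hodge bundle \cite{GK}.
\item[(f)] An endomorphism of $A$ over a connected $S$-scheme is called
{\sl special} if its realizations lie in the $\LL_\ell$ and in
$\LL_{\cris}$. This may be checked at one geometric point. The special
endomorphisms form a positive definite lattice \cite{MP2}. At a
supersingular $k$-point this lattice has rank $21$ and spans each
realization \cite{MP1,HP}.
\end{enumerate}

\begin{lem}\label{proper}
The closed subset of $S$ on which the slopes of $\LL_{\cris}$ lie in
$[-1/3,1/3]$ is proper.
\end{lem}

\begin{proof}
Otherwise there is a map to this subset from a smooth curve over a
finite field that does not extend to a point $v$ at infinity, even after
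a finite cover. Then $A$ has potentially bad reduction at $v$. After a
finite cover, inertia at $v$ acts on $H^1_\ell(A)$ unipotently and
nontrivially. The kernel of $\mathrm{GSpin}\to\mathrm{SO}$ is a torus,
so the monodromy operator $\nu$ on $\LL_\ell$ is nonzero.

Let $j\ge1$ be maximal with $\nu^j\ne0$. The image of $\nu^j$ is fixed
by inertia and carries a perfect pairing with values in $\Q_\ell(j)$.
So Frobenius at $v$ has an eigenvalue of normalized valuation at most
$-1/2$ on the inertia invariants. But by \cite[\S 1.10]{De2}, a lower
bound for the valuations of the Frobenius eigenvalues that holds at all
closed points of the curve also holds on the inertia invariants at $v$.
By (d), $-1/3$ is such a bound. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{kthree}]
If $X$ is supersingular, so is $A_y$. Then the $y^*\LL_\ell$ become
trivial over a finite extension, and $B=E^{21}$ will do.

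Suppose that $X$ has finite height $h\ge3$. Let $Z=Z^0$ be the
normalization of the closure of a component through $y$ of the stratum
of dimension $20-h$. Let $Z_j$ be the preimage of the strata of
dimension at most $j$. By Lemma \ref{proper} and (e), $Z$ is projective
and all strata of dimension at most $20-h$ are affine. This gives
condition (i) of Theorem \ref{crit}. Put
$$\cV_\ell=\LL_\ell\otimes H^1_\ell(E),\qquad
\cE=\LL_{\cris}\otimes H^1_{\cris}(E),$$
with the product pairing. The extreme generic slopes of $\cE$ are
$1/2\pm1/h$, which gives (ii). The scheme $A$ is supersingular over
$\Sigma=Z_1$, which gives (iv).

By Lemma \ref{local} and (f), the special endomorphisms with $p$
inverted form a locally constant \'etale sheaf on the connected scheme
$\Sigma$, and its local sections trivialize the $\LL_\ell$ and
$\LL_{\cris}$. Let $L$ be the lattice of special endomorphisms at one
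point of $\Sigma$. Put $B_0=E\otimes_\Z L$, polarized by the quadratic
form of $L$. The orthogonal group of $L[1/p]$ acts on $B_0$ by
$p$-quasi-isogenies that preserve the polarization. The form identifies
$H^1(B_0)$ with $L\otimes H^1(E)$ in each rational cohomology theory.
This gives (iii), after rescaling the pairing by a constant. Theorem
\ref{crit} and Remark \ref{descent} finish the proof.
\end{proof}

\section{Examples}

Let $g\ge3$ be odd and let $A$ have the two slopes $(g\mp1)/2g$. For the
$m$-th exterior power we have $w=\min(m,2g-m)/2g\le1/2$. So Theorem
\ref{main} applies to every odd cohomology group of $A$. In the middle
degree it gives an abelian variety of dimension $\frac12\binom{2g}{g}$.

Take for instance $g=5$, and let $A$ be the generic member of the Newton
stratum of $\cA_5$ with slopes $2/5$ and $3/5$. Its monodromy group
contains $\Sp_{10}$ \cite{CO}, so Corollary \ref{big} applies. For $\mu$
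with at most five parts, $w(A,\mu)=|\mu|/10$. Hence a weight one
constituent of the twisted cohomology of a power of $A$ occurs in an
abelian variety if and only if its highest weight $\mu$ has $|\mu|=1$,
$3$ or $5$. The representations $H^3_\ell(A)(1)$ and $H^5_\ell(A)(2)$
give varieties of dimensions $60$ and $126$. They are not isogenous to
products of copies of $A$ and constant varieties, since their $H^1$
contains the third, respectively the fifth, fundamental representation
of $\Sp_{10}$.

For an example given by equations, let $p=2$ and consider the genus $3$
curves
$$C_a:\ y^2+y=x^7+ax^5,\qquad a\in K.$$
They have $2$-rank zero and are not supersingular \cite{SZ}, so their
slopes are $1/3$ and $2/3$. By Theorem \ref{main}, the twisted third
cohomology of the jacobian of $C_a$ is, over a finite extension of $K$,
the $H^1$ of an abelian variety of dimension $10$. For a single copy of
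$H^1_\ell(C_a)$ we have $w=1/6$. Thus, for all $a,b,c\in K$, Theorem
\ref{schur} provides an abelian variety $B$ of dimension $108$ over a
finite extension of $K$ with
$$H^1_\ell(B)\cong
H^1_\ell(C_a)\otimes H^1_\ell(C_b)\otimes H^1_\ell(C_c)(1).$$

\end{document}
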